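\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sZ}{\mathcal{Z}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\IM}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
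\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{qn}[thm]{Question}

\begin{document}
\title{Refined height pairing over an arithmetic base}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Height pairing, motivated cycles, alterations}
\subjclass[2020]{14C25, 14G40, 14C17}

\begin{abstract}
Let $B$ be a regular scheme of finite type over a field or over $\Z$, and let $X$ be a smooth projective variety of dimension $d$ over its function field. We construct a refined height pairing
\[CH^i(X)^\sharp\times CH^{d+1-i}(X)^\sharp\to CH^1(B)\]
with rational coefficients, in the style of Kahn's pairing over a field. The groups $CH^i(X)^\sharp$ contain the smash-nilpotent cycles, and membership in them is invariant under deformation. They contain all homologically trivial cycles when $X$ is a complete intersection of odd dimension, whatever its reduction. The same holds for any $X$ under the weight-monodromy conjecture alone. Over a number field, this defines the Beilinson--Bloch height in all these cases. Over a function field, we prove the Hodge index inequality in every codimension.
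\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $B$ be an integral regular scheme of positive dimension, of finite type over a field or over $\Z$, with function field $K$. Let $X$ be a smooth projective $K$-variety of dimension $d$. When $B$ is smooth over a field, Kahn \cite{kahn} defines a height pairing with values in $CH^1(B)$ on certain subgroups $CH^i(X)^{(0)}$. He shows that they contain the algebraically trivial cycles, and conjectures that they contain all numerically trivial ones. He leaves open the case where $B$ is flat over $\Z$.

In this paper we define, for every $B$ as above, subgroups $CH^i(X)^\sharp$ of the Chow groups with rational coefficients and a pairing
\begin{equation}\label{eq0}
CH^i(X)^\sharp\times CH^{d+1-i}(X)^\sharp\to CH^1(B).
\end{equation}
It is compatible with correspondences and is a sum of rational local terms. The main point is the size of its domain in mixed characteristic. Theorem \ref{main} asserts the following.
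\begin{itemize}
\item $CH^i(X)^\sharp$ contains every smash-nilpotent cycle. By a conjecture of Voevodsky \cite{voe}, these should be all the numerically trivial cycles.
\item Membership in $CH^i(X)^\sharp$ is invariant under smooth deformations of the variety together with the cycle.
\item $CH^i(X)^\sharp$ contains every homologically trivial cycle if $X$ is a complete intersection of odd dimension, or an abelian variety over a number field. Nothing is assumed on the reduction.
\item It contains every homologically trivial cycle on an arbitrary $X$ if the weight-monodromy conjecture holds in dimensions $\le d$, as it does when $B$ lies over a field. The local terms are then Beilinson's $l$-adic local indices, which are therefore rational and independent of $l$.
\end{itemize}
When $K$ is a number field, one may add the archimedean terms. This gives the real-valued height pairing of Beilinson \cite{bei} and Bloch \cite{bloch} in each of these cases (Corollary \ref{numberfield}).
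\bigskip

Beilinson and Bloch assume that a homologically trivial cycle extends to a regular model so as to be trivial on all fibres. K\"unnemann \cite{kun1} and S.~Zhang \cite{zhang}, building on Bloch--Gillet--Soul\'e \cite{bgs}, deduce the existence of such extensions from the standard conjectures of Lefschetz and Hodge type for the strata of semistable fibres. For abelian varieties see \cite{kun2,kun3}, and \cite{oai1} for the standard conjecture of Hodge type; we include this case mainly as an example. Over a field, R\"ossler and Szamuely \cite{RS} construct a cohomological pairing on all homologically trivial cycles and conjecture that it comes from $CH^1(B)$.

We follow Kahn's construction, with one change: the vertical correction of a cycle may be a \emph{motivated} class in the sense of Andr\'e \cite{andre}. This is useful because intersection numbers of motivated classes are rational and satisfy a Hodge inequality in every characteristic (Theorem \ref{tool}). That theorem serves here as a tool. As we know of no published proof, we give one in the appendix. Related rationality statements for abelian varieties are in \cite{oai2}.

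For $B$ projective over a field, we also prove the non-strict form of Beilinson's Hodge index conjecture, in all codimensions and characteristics (Theorem \ref{index}). Codimension $1$ is treated in \cite[\S 6]{kahn}, and characteristic $0$ is accessible by Hodge theory.
\bigskip

One would like \eqref{eq0} to be defined on all homologically trivial cycles for every $X$. We fall short of this: for a general $X$ in mixed characteristic, we cannot remove the weight-monodromy hypothesis. Nor do we show that our corrections are algebraic, so \cite[Conj. 5.1]{kahn} remains open. The pairing \eqref{eq0} agrees with Kahn's on algebraically trivial cycles and on locally homologically trivial ones, but we claim no inclusion between $CH^i(X)^{(0)}$ and $CH^i(X)^\sharp$.

\subsection*{Contents}
Section \ref{s1} reviews motivated classes and some linear algebra. The local pairing is defined in Section \ref{s2}. Section \ref{s3} treats smash-nilpotent cycles and deformations, and Section \ref{s4} homologically trivial cycles. Section \ref{s5} globalises, and Section \ref{s6} proves the index theorem. The appendix uses only the definitions of \S\ref{s1.1}.

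\subsection*{Notation and conventions}
Chow groups have rational coefficients. We write $CH^i_l(X)$ for the kernel of the geometric $l$-adic cycle map, and omit Tate twists. A cycle $\alpha$ is \emph{smash-nilpotent} if $\alpha^{\times n}=0$ in $CH^*(X^n)$ for some $n$.

On a regular scheme, cycles with supports are rational combinations of localised Chern characters of perfect complexes. They therefore have products and pull-backs, which satisfy the projection formula \cite[\S 8]{gs}, \cite[Ch. 18, 20]{fulton}. Alterations are always taken from \cite[Th. 4.1 and 6.5]{dJ}.

\numberwithin{equation}{section}

\section{Motivated classes}\label{s1}

\subsection{Review of motivated classes}\label{s1.1}
In this subsection and in the appendix, varieties are smooth, projective and equidimensional over an algebraically closed field $k$. We put $H^*(Y)=\prod_l H^*(Y,\Q_l)$, where $l$ runs through the primes invertible in $k$.

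Let $L$ be an ample class on a variety $Y$ of dimension $d$. By hard Lefschetz \cite{weil2}, it belongs to an $\mathfrak{sl}_2$-triple with lowering operator $\Lambda$. The Weyl element $w$ is given by
\[w(L^sx/s!)=(-1)^sL^{m-s}x/(m-s)!\]
for $x$ primitive of degree $d-m$. It is multiplicative for products of polarised varieties. We put $*=(-1)^{a(a+1)/2}w$ on $H^a(Y)$, so that $*^2=1$, and
\[(x,y)=\int x\cdot *y,\qquad \|x\|^2=(x,x).\]
Adjoints for this form are denoted by $\dagger$. Transposes refer to the Poincar\'e pairing.

\begin{defn}[cf. \cite{andre}]
The \emph{motivated classes} form the smallest family of graded $\Q$-subspaces $A^*(Y)\subset H^{2*}(Y)$ which contains the cycle classes and the classes of all the operators $\Lambda$, and is stable under products, pull-backs and push-forwards.
\end{defn}

The K\"unneth and Lefschetz projectors, the inverse Lefschetz isomorphisms, $w$ and $*$ are polynomials in $L$ and $\Lambda$ \cite[1.4]{kleiman}. Hence they are motivated. So are suitable left inverses of the weak Lefschetz injections.

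\begin{thm}\label{tool}
a) One has $A^0(\Spec k)=\Q$, embedded diagonally.\\
b) One has $\|x\|^2\ge 0$ for every motivated class $x$.
\end{thm}

\begin{proof} See the appendix. \end{proof}

Call a motivated class \emph{null} if it is orthogonal to all motivated classes. By Cauchy--Schwarz, this means $\|x\|^2=0$. By a), a motivated class is null as soon as one of its $l$-adic components vanishes. Let $\bar A^*(Y)$ be the quotient of $A^*(Y)$ by the null classes. It is a finite-dimensional $\Q$-algebra, with pull-backs, push-forwards and hard Lefschetz, on which $(\,,)$ is positive definite.

For a motivated map $u:H^a(Y)\to H^b(Y')$ one has
\begin{equation}\label{trace}
\tr(u^\dagger u)=\|u\|^2,
\end{equation}
as is seen by checking the polarised identity on decomposable tensors. A null endomorphism is nilpotent, since its powers have trace $0$.

\subsection{Lefschetz complexes}\label{s1.2}
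The following formalism is due to Deligne, M.~Saito and Guill\'en--Navarro Aznar; see \cite{gna,bgs,saito}. We recall the proofs, since it will be used in three different settings.

Let $C^m$, $0\le m\le d$, be graded vector spaces in characteristic $0$. Suppose that each has a Poincar\'e pairing and a self-transposed hard Lefschetz operator $L$, both centred in degree $d-m$. Let $\rho:C^m\to C^{m+1}$ be maps of degree $0$ commuting with $L$, with transposes $\gamma$. Both $\rho$ and $\gamma$ are highest weight vectors of weight $1$ for $\mathfrak{sl}_2$. Such an operator $T$ satisfies $w^{-1}Tw=[\Lambda,T]$. As $\rho^\dagger=*\gamma*$ and $\gamma^\dagger=*\rho*$, we get
\begin{equation}\label{kahler}
\rho^\dagger=[\Lambda,\gamma],\qquad \gamma^\dagger=-[\Lambda,\rho].
\end{equation}

Assume now that $\rho^2=0$, and that $\rho\gamma+\gamma\rho=0$ on $C^m$ for $m\ge1$. Put $E=\bigoplus_{0\le s\le m}C^me_{m,s}$, with $e_{m,s}=0$ outside this range, and
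\[N(xe_{m,s})=xe_{m,s+1},\qquad \partial(xe_{m,s})=\rho x\,e_{m+1,s+1}+\gamma x\,e_{m-1,s}.\]
We place $xe_{m,s}$ in $E^n_r$, where $n=\deg x+m$ and $r=m-2s$. Then $\partial^2=0$, the operators $\partial,N,L$ commute, $N^r:E_r\to E_{-r}$ is bijective, and $C^0=E_0\cap\Ker N$.

Extend $(\,,)$ to $E$ by making the $e_{m,s}$ orthogonal, of square $s!/(m-s)!$. Then $N^\dagger e_{m,s}=s(m-s+1)e_{m,s-1}$, so $N$ and $N^\dagger$ generate a second $\mathfrak{sl}_2$. We have
\[\partial^\dagger(xe_{m,s})=s\,\rho^\dagger x\,e_{m-1,s-1}+(m+1-s)\,\gamma^\dagger x\,e_{m+1,s}.\]
Let $W$ be the product of the two Weyl elements. By \eqref{kahler}, the last formula reads
\begin{equation}\label{adj}
\partial^\dagger=-[\Lambda,[N^\dagger,\partial]]=-W^{-1}\partial W.
\end{equation}
Put $\Delta=\partial\partial^\dagger+\partial^\dagger\partial$. Then $[L,\Delta]=-[N^\dagger,\partial^2]=0$, and likewise $[N,\Delta]=0$. So $\Delta$ commutes with $\partial$, $\partial^\dagger$ and both copies of $\mathfrak{sl}_2$.

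Write $E=E'\oplus E''$, with $\Delta$ nilpotent on $E'$ and invertible on $E''$. The complex $E''$ is contracted by $G=\partial^\dagger\Delta^{-1}$.

\begin{lemma}\label{hodge}
a) Let $a\in C^0$ with $\rho a=0$, and let $h$ be its component in $E'$. Then $h\in C^0$ and $a=h+\gamma\rho\xi$, where $\xi$ is the $C^0$-component of $GNG(a-h)$.\\
b) Suppose that the $C^m$ are $\Q$-vector spaces and that $(\,,)$ is positive definite. Then $\gamma\rho C^0$ is the radical of the Poincar\'e pairing on $C^0\cap\Ker\rho$. The quotient $\sH$ satisfies hard Lefschetz, and its form $(\,,)$ is positive definite.
\end{lemma}

\begin{proof}
a) The projection onto $E'$ preserves $E_0\cap\Ker N$. Put $x=G(a-h)\in E''_1$. Then $\partial Nx=N(a-h)=0$, so $Nx=\partial z$ with $z=GNx\in E_0$. Write $z=\xi+Nz'$. Since $N:E_1\to E_{-1}$ is bijective, $x=\rho\xi\,e_{1,0}+\partial z'$. Hence $a-h=\partial x=\gamma\rho\xi$.

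b) Here $E'=\Ker\partial\cap\Ker\partial^\dagger$. So $E'\cap C^0$ is an $\mathfrak{sl}_2$-submodule contained in $\Ker\rho$, and the Poincar\'e pairing is nondegenerate on it. The space $\gamma\rho C^0$ lies in $\Ker\rho$ and is orthogonal to it. We conclude by a).
\end{proof}

\section{The local height pairing}\label{s2}

In Sections \ref{s2} to \ref{s4}, $\sO$ is a complete discrete valuation ring with fraction field $F$ and separably closed residue field $k$.

\subsection{The set-up}\label{s2.1}
Let $S$ be a projective $k$-scheme. By an element $y\in\bar A^*(S)$ we mean a family of classes $y_T\in\bar A^*(T)$, compatible with pull-backs, indexed by the morphisms $T\to S_{\bar k}$ with $T$ smooth and projective. For $z\in CH_*(S)$ we define $\int_zy\in\Q$ by writing $z_{\bar k}$ as a combination of push-forwards of such $[T]$ and integrating the $y_T$. This is well defined: two alterations are dominated by a third, and the subvariety carrying a rational equivalence may itself be altered.

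If $S$ is the special fibre of a flat projective $\sO$-scheme and $z$ is a cycle class on the generic fibre, $\int_zy$ denotes the integral over the specialisation of $z$ \cite[20.3]{fulton}.

A \emph{semistable scheme} is a projective strictly semistable scheme $\sX$ over the valuation ring of a finite extension of $F$. We view it as an $\sO$-scheme, and compute all degrees over $k$. Let $X$ be its generic fibre and $Y$ its reduced special fibre, with components $\iota_a:Y_a\hookrightarrow\sX$. Let $Y^{(m)}$ be the disjoint union of their $(m+1)$-fold intersections. We fix an ample class $L$ on $\sX$.

Then \S\ref{s1.2} applies to $C^m=\bar A^*(Y^{(m)})$, with $\rho$ the alternating sum of the restrictions. Indeed, for $m\ge 1$ the operator $\rho\gamma+\gamma\rho$ is multiplication by the class of the principal divisor $\sum Y_a$. For the same reason, the correspondence $\mu=(\iota_b^*\iota_{a*})$ on $C^0$ equals $-\gamma\rho$. We have $\bar A^*(Y)=C^0\cap\Ker\rho$, and we put
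\[\sH^*(\sX)=\bar A^*(Y)/\IM\mu.\]
By Lemma \ref{hodge} b), this algebra satisfies Poincar\'e duality and hard Lefschetz, with a positive definite form $(\,,)$.

\subsection{Admissible cycles}
Let $S\subset X$ be closed and let $\alpha\in CH^i_S(X)$.

\begin{defn}
An \emph{extension} of $\alpha$ is a pair $\hat\alpha=(\bar\alpha,\xi)$, where $\bar\alpha\in CH^i_{\bar S\cup Y}(\sX)$ restricts to $\alpha$ and $\xi\in\bar A^{i-1}(Y^{(0)})$. Its \emph{curvature} is
\[c(\hat\alpha)=\bar\alpha|_Y+\mu\xi\in\bar A^i(Y).\]
It is \emph{admissible} if $c(\hat\alpha)=0$.
\end{defn}

Let $\hat\beta=(\bar\beta,\zeta)$ extend a class of codimension $\dim X+1-i$ whose support is disjoint from $S$. We set
\[\hat\alpha\cdot\hat\beta=\deg(\bar\alpha\cdot\bar\beta)+\int_{Y^{(0)}}\big(\xi\cdot\bar\beta|_Y+\bar\alpha|_Y\cdot\zeta+\mu\xi\cdot\zeta\big)\in\Q.\]
This is symmetric, and $\hat\alpha\cdot(0,\zeta)=\int c(\hat\alpha)\zeta$. Two extensions of $\beta$ differ by vertical terms. So if $\hat\alpha$ is admissible, $\hat\alpha\cdot\hat\beta$ does not depend on the extension of $\beta$.

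The class of $c(\hat\alpha)$ in $\sH^i(\sX)$ depends only on the image of $\alpha$ in $CH^i(X)$. Lemma \ref{hodge} b) therefore gives:

\begin{lemma}\label{criterion}
The class $\alpha$ has an admissible extension if and only if $\int_\alpha y=0$ for all $y\in\bar A^*(Y)$.\qed
\end{lemma}

\subsection{Independence from the model and functoriality}

\begin{lemma}\label{proj}
An $\sO$-morphism $f:\sX'\to\sX$ of semistable schemes induces maps $f^*$ and $f_*$ on extensions, lifting the usual ones, such that
\[c(f^*\hat\alpha)=f^*c(\hat\alpha),\qquad f^*\hat\alpha\cdot\hat\beta=\hat\alpha\cdot f_*\hat\beta.\]
Both maps preserve admissibility, and $f^*$ induces a map $\sH^*(\sX)\to\sH^*(\sX')$.
\end{lemma}

\begin{proof}
Write $f^*Y_a=\sum_bn_{ab}Y'_b$. If $n_{ab}\neq0$, then $f$ induces $f_{ab}:Y'_b\to Y_a$. Choose one such index $a(b)$ for each $b$, and put
\begin{align*}
f^*(\bar\alpha,\xi)&=\Big(f^*\bar\alpha,\big(\textstyle\sum_an_{ab}f_{ab}^*\xi_a\big)_b\Big),\\
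f_*(\bar\beta,\zeta)&=\Big(f_*\bar\beta,\textstyle\sum_b(f_{a(b)b})_*\zeta_b\Big).
\end{align*}
On both sides of the first identity, the contribution of $\xi_a$ to the component on $Y'_b$ is given by the correspondence $f^*Y_a\cdot Y'_b\in CH_*(f^{-1}(Y_a)\cap Y'_b)$. It is computed in the two possible orders, which agree \cite[Th. 2.4]{fulton}.

The first identity gives the second for $\hat\beta=(0,\zeta)$. For $\hat\beta=(\bar\beta,0)$, the second follows from the projection formulas for $\bar\alpha$ and for the divisors $Y_a$. Finally, an extension is admissible if and only if it is orthogonal to all $(0,\zeta)$, and both maps preserve extensions of this form.
\end{proof}

\begin{defn}\label{local}
Let $X$ be a connected smooth projective $F$-scheme of dimension $d$. Choose an alteration $\pi:X'\to X$, where $X'$ is the generic fibre of a semistable scheme. A cycle $\alpha$ on $X$ is \emph{admissible} if $\pi^*\alpha$ has an admissible extension $\hat\alpha$. For admissible $\alpha,\beta$ with disjoint supports and codimensions adding up to $d+1$, we set
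\[\langle\alpha,\beta\rangle_\sO=\hat\alpha\cdot\hat\beta/\deg\pi\in\Q.\]
For disconnected $X$, we sum over the components.
\end{defn}

\begin{prop}\label{corr}
a) Definition \ref{local} is independent of all choices. Admissibility is unaffected by finite extensions of $F$.\\
b) Let $\Gamma$ be a cycle on $X_1\times X_2$. If $\alpha$ is admissible on $X_1$, so is $\Gamma_*\alpha$. If moreover $\beta$ is admissible on $X_2$ and $|\Gamma|\cap(|\alpha|\times|\beta|)=\emptyset$, then
\[\langle\Gamma_*\alpha,\beta\rangle_\sO=\langle\alpha,\Gamma^*\beta\rangle_\sO.\]
c) Suppose that $\alpha$ extends to a cycle $\bar\alpha$ on a regular proper model of $X$, with zero $l$-adic class on the special fibre. Then $\alpha$ is admissible. For admissible $\beta$, one has $\langle\alpha,\beta\rangle_\sO=\deg(\bar\alpha\cdot\bar\beta)$ for any extension $\bar\beta$ to this model.
\end{prop}

\begin{proof}
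b) Choose alterations $\pi_1,\pi_2$ as in the definition. Write the refined pull-back $(\pi_1\times\pi_2)^!\Gamma$ as $\sum n_Z(p_Z,q_Z)_*[Z]$. Here each $Z$ lies over $|\Gamma|$ and is the generic fibre of a semistable scheme mapping to both models. By Lemma \ref{proj}, $\sum n_Zq_{Z*}p_Z^*\hat\alpha$ is an admissible extension of $\deg\pi_1\cdot\pi_2^*\Gamma_*\alpha$. The symmetric statement holds for $\beta$, and $q_{Z*}p_Z^*\hat\alpha\cdot\hat\beta=\hat\alpha\cdot p_{Z*}q_Z^*\hat\beta$.

a) Take for $\Gamma$ the diagonal. For the second claim, an alteration of a component of $X_{F'}$ is one of $X$.

c) Alter the given model by $f$. Then $(f^*\bar\alpha,0)$ is admissible.
\end{proof}

\section{Smash-nilpotent cycles and deformations}\label{s3}

\subsection{Smash-nilpotence}

\begin{prop}\label{smash}
If $\alpha^{\times n}$ is admissible for some $n\ge1$, so is $\alpha$. In particular, smash-nilpotent cycles are admissible.
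\end{prop}

\begin{proof}
By Proposition \ref{corr} we may assume that $X$ has a strictly semistable model $\sX$ over $\sO$ and is geometrically connected. Choose a semistable alteration $\pi:\sZ\to\sX^n$. For $y\in\bar A^*(Y)$, Lemma \ref{criterion} gives
\[0=\int_{\pi^*\alpha^{\times n}}\pi^*y^{\times n}=\deg\pi\cdot\Big(\int_\alpha y\Big)^n,\]
because specialisation commutes with push-forwards and exterior products. We apply Lemma \ref{criterion} again.
\end{proof}

Algebraically trivial cycles are smash-nilpotent \cite{voe,voisin}, hence admissible.

\subsection{Deformation}

\begin{thm}\label{deform}
Let $U$ be a smooth geometrically connected $F$-curve, and let $f:V\to U$ be smooth and projective with geometrically connected fibres. Let $\alpha\in CH^i(V)$ and $t_0,t_1\in U(F)$. If $\alpha_{t_0}$ is admissible, so is $\alpha_{t_1}$.
\end{thm}

\begin{proof}
We extend $F$ freely. Put $X=V_{t_1}$, and compactify $f$ over the smooth completion of $U$. Choose an alteration $\pi:V'\to\bar V$ with a strictly semistable pair $(\sV',\bigcup\sD_j)$ in the sense of \cite[6.3]{dJ}, such that the $D_j$ are the components of $\pi^{-1}(X)$. All intersections $\sD_J=\bigcap_{j\in J}\sD_j$ are then semistable and transversal to the strata of the special fibre. Write $\eta=\sum m_j[D_j]$ for the pull-back of $[t_1]$, and let $\alpha'\in CH^i(V')$ extend $\pi^*\alpha$.

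\subsubsection*{Step 1} \emph{The class $\alpha'\eta$ is zero in $\sH^*(\sV')$.} It is algebraically equivalent to $\alpha'\cdot\pi^*f^*[t_0]$, which is the image of $\alpha_{t_0}$ under a correspondence. So it is admissible, by Propositions \ref{corr} and \ref{smash}.

\subsubsection*{Step 2} \emph{If $y_j\in\sH^*(\sD_j)$ are classes which agree on the $\sD_j\cap\sD_k$, then $\sum m_j\int\alpha'y_j=0$.}

We apply \S\ref{s1.2} a second time, to $C^m=\bigoplus_{|J|=m+1}\sH^*(\sD_J)$. The Poincar\'e pairing of $\sH^*(\sD_J)$ is weighted by $\prod_{j\in J}m_j>0$, and $\rho$ is the alternating sum of the restrictions. Then $\gamma$ is the alternating sum of the Gysin maps, multiplied by the $m_j$. By transversality, these maps are computed on each component of the special fibre. Hence $\rho\gamma+\gamma\rho$ is multiplication by $\eta$ on $C^m$ for $m\ge1$. This is zero, because $\eta$ is trivial on the generic fibre of each $\sD_J$.

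Let $\sH$ be the space given by Lemma \ref{hodge} b). Restriction defines $r:\sH^*(\sV')\to\sH$. Its transpose $g$ is the weighted sum of the Gysin maps, so $gr$ is multiplication by $\eta$. The restriction of $g(y)$ to $C^0$ is $-\gamma\rho y$, so $rg=0$. By \eqref{kahler}, applied to $r$ and $g$,
\[rr^\dagger-g^\dagger g=[\Lambda,rg]=0.\]
Step 1 says that $gr\alpha'=0$. Hence $rr^\dagger r\alpha'=0$, and $r\alpha'=0$ by positivity. This is the claim.

\subsubsection*{Step 3} Let $q:X''\to X$ be an alteration with a semistable model $\sX''$, and let $y\in\bar A^*(Y'')$. Put $\Gamma_J=q^![D_J]$, a cycle class on $D_J\times_XX''\subset D_J\times X''$. Define $y_J\in\sH^*(\sD_J)$ by
\[\int y_Jz=\int_{\Gamma_J}z\times y\qquad\text{for all }z\in\sH^*(\sD_J).\]
The right side vanishes for $z\in\IM\mu$: alter the components of $\Gamma_J$ and use Lemma \ref{proj}.

Let $\iota:\sD_j\cap\sD_k\hookrightarrow\sD_j$. For any cycle $\Gamma$ on $D_j\times X''$ we have
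\[\int_\Gamma\iota_*z\times y=\int_{\iota^!\Gamma}z\times y.\]
Indeed $\iota^!$ commutes with specialisation, so we may replace $\Gamma$ by a connected smooth variety mapping to the special fibre. It maps into a single smooth component of $(\sD_j)_{\bar k}$, and there the identity is the base change formula for Gysin maps. Since $\iota^!\Gamma_j=\Gamma_{\{j,k\}}$, the $y_j$ agree on double intersections.

Finally $\sum m_j\pi_*[D_j]=\deg\pi\cdot[X]$. So Step 2 gives
\[0=\sum m_j\int\alpha'y_j=\deg\pi\cdot\int_{q^*\alpha_{t_1}}y,\]
and we conclude by Lemma \ref{criterion}.
\end{proof}

\subsection{Example: complete intersections}
A given cycle need not deform with the variety. We deform instead a cycle which expresses finite-dimensionality of the motive. We then use Kimura's remark that cycles on an oddly finite-dimensional motive are smash-nilpotent \cite{kimura}.

\begin{cor}\label{ci}
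Let $X\subset\P^M_F$ be a smooth complete intersection of odd dimension $d$. Every cycle of degree $0$ on $X$ is admissible.
\end{cor}

\begin{proof}
Let $L$ be the hyperplane class, and put
\[e=\Delta_X-\frac1{\deg X}\sum_{a=0}^dL^a\times L^{d-a}.\]
In cohomology, $e$ is the projector onto $H^d(X)$. For $n>\dim H^d(X)$, consider the cycle
\[s=\frac1{n!}\sum_{\sigma\in\mathfrak S_n}\sigma\circ e^{\times n}\]
on $X^{2n}$. Since $d$ is odd, it projects onto the $n$-th exterior power of $H^d(X)$. So it is homologically trivial.

The cycle $s$ exists in the family of all smooth complete intersections of the same multidegree, which is parametrised by an open subset of an affine space. As $k$ is infinite, some member $X_0/F$ has good reduction. On $X_0$, $s$ is admissible by smooth proper base change and Proposition \ref{corr} c). Theorem \ref{deform}, applied along the line through $X_0$ and $X$, shows that $s$ is admissible for $X$.

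If $\alpha$ has degree $0$, then $e_*\alpha=\alpha$. Hence $\alpha^{\times n}=s_*\alpha^{\times n}$. This is the image of $s$ under a correspondence, so it is admissible. We conclude by Proposition \ref{smash}.
\end{proof}

\section{Homologically trivial cycles}\label{s4}

\subsection{The weight spectral sequence}
Fix a prime $l$ invertible in $k$, and let $\sX$ be semistable of relative dimension $d$. We now apply \S\ref{s1.2} to $C^m=H^*(Y^{(m)}_{\bar k},\Q_l)$.

Up to the signs of the summands, $(E,\partial)$ is the $E_1$-term of the Rapoport--Zink spectral sequence \cite{rz}, \cite[\S 2]{saito}. This sequence degenerates at $E_2$ \cite[Th. 1.1]{ito}. Thus $H^n(E,\partial)=\Gr^WH^n(X_{\bar F},\Q_l)$, compatibly with $L$ and with the specialisation map from $H^n(Y)$. The \emph{weight-monodromy conjecture} for $X$ says that
\[N^r:H^n(E)_r\to H^n(E)_{-r}\]
is bijective for all $n$ and all $r\ge0$. It holds in equal characteristic (loc. cit.).

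By Bertini there are chains $\sX=\sX_d\supset\dots\supset\sX_0$ of hypersurface sections for $L$, transversal to all strata. We say that $\sX$ \emph{satisfies $(WM_l)$} if the conjecture holds for every member of one such chain.

The operator $\Delta$ is motivated, so its characteristic polynomial is rational by Theorem \ref{tool}. Hence $G$ and the projector $e$ onto $E'$ are motivated.

\begin{prop}\label{strict}
If $\sX$ satisfies $(WM_l)$, then $\partial=0$ on $E'$.
\end{prop}

\begin{proof}
We have $0=\tr(\Delta e)=2\tr((\partial e)^\dagger\partial e)$. By \eqref{trace} and Theorem \ref{tool}, all components of $\partial e$ are null. It follows that $\partial$ vanishes on $E'^n$ if and only if there is a motivated $u:E^{n+1}\to E^n$ with $\partial u\partial=\partial$ on $E^n$. In one direction, take $u=G$. In the other, $eu\partial e$ is both idempotent and nilpotent, hence zero.

We argue by induction on $d$, as in \cite[Th. 0.3]{saito}. By weak Lefschetz on the strata, $E^n(\sX)\to E^n(\sX_{d-1})$ is bijective for $n\le d-2$ and injective for $n=d-1$, with motivated left inverses. The criterion above then gives $\partial=0$ on $E'^n$ for $n\le d-2$. Therefore $\partial^\dagger=0$ on $E'^n$ for $n\le d-1$. By \eqref{adj}, $\partial=0$ on $E'^n$ for $n\ge d+1$. For the same reason, the case $n=d$ follows from the case $n=d-1$, which we now treat.

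Let $Z=E'^{d-1}\cap\Ker\partial=H^{d-1}(E)$. By the weight-monodromy conjecture, $Z$ is stable under $N^\dagger$. It contains $LE'^{d-3}$, so $WZ=LZ$. Hard Lefschetz on $X$ gives $LZ\cap\IM\partial=0$. The orthogonal of $Z$ in $E'^{d-1}$ is $C=\partial^\dagger E'^d=W^{-1}\partial E'^d$. Hence $E'^{d-1}=Z\oplus C$, and $C$ is stable under $N$, $N^\dagger$ and $\Delta$.

Suppose $C\ne0$. Choose $x\neq0$ in some $C_{-r}$, $r\ge0$, with $Nx=\Delta x=0$. As $\partial^\dagger x=0$, we get $\partial^\dagger\partial x=0$. So $y=W\partial x\in E'^d_{r+1}$ is a cocycle. Both $N$ and $L$ kill $\partial x$, so $N^{r+1}y$ is a nonzero multiple of $\partial x$.

By the weight-monodromy conjecture in degree $d$, $y=\partial x'$ for some $x'\in C_{r+2}$. Since $\partial$ is injective on $C$, $N^{r+1}x'$ is a nonzero multiple of $x$. Then $N^{r+2}x'=0$, so $x'=0$ and $x=0$. This is a contradiction.
\end{proof}

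\subsection{Comparison with Beilinson's local index}
Beilinson \cite[\S 2]{bei} attaches a local index in $\Q_l$ to two disjoint cycles whose classes vanish in $H^*(X,\Q_l)$, the cohomology of $X$ over $F$. An alteration multiplies it by the degree. On a regular model, it is the trace of the cup product of two classes with supports extending those of the cycles, provided that the first has zero image in the cohomology of the model. He conjectures that the index is rational and independent of $l$ \cite[2.2]{bei}.

\begin{thm}\label{compare}
Suppose that $X$ has an alteration with a semistable model satisfying $(WM_l)$. Then all elements of $CH^*_l(X)$ are admissible. On such cycles, $\langle\,,\rangle_\sO$ is Beilinson's $l$-adic index.
\end{thm}

\begin{proof}
We may assume that $X$ itself has such a model. Let $\alpha\in CH^i_l(X)$, and let $a$ be the motivated class $\bar\alpha|_{Y^{(0)}}$. Lemma \ref{hodge} a) gives $a+\mu\xi=h$, with $h$ and $\xi$ motivated. By Proposition \ref{strict}, the $l$-adic component of $h$ is the class of $a$ in $H^{2i}(E)_0$. This is the graded class of $\alpha$, which is zero. So $h$ is null and $(\bar\alpha,\xi)$ is admissible.

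Consider the class $\bar\alpha+\sum\iota_{a*}\xi_a$ in $H^{2i}(\sX,\Q_l(i))=H^{2i}(Y,\Q_l(i))$. It vanishes on $Y^{(0)}$, so it lies in the part of weights $<0$. On the other hand, it is determined by finitely many data on $Y$: vector bundles, the line bundles $\sO(Y_a)|_Y$ with their sections, and the cycles defining the $\xi_a$. It is therefore invariant under the Galois group of a finitely generated field of definition. Hence it is zero, and Beilinson's index is $(\bar\alpha,\xi)\cdot(\bar\beta,0)$.
\end{proof}

\section{The refined height pairing}\label{s5}

\subsection{Global height pairing}
Let $B,K,X$ be as in the introduction. For a point $b\in B^{(1)}$ of codimension $1$, let $\sO_b$ be the completed strict henselisation of $\sO_{B,b}$.

\begin{defn}
$CH^i(X)^\sharp$ is the group of classes which are admissible over $\sO_b$ for all $b\in B^{(1)}$.
\end{defn}

\begin{thm}\label{main}
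a) The formula
\[\langle\alpha,\beta\rangle=\sum_{b\in B^{(1)}}\langle\alpha,\beta\rangle_{\sO_b}\,[b],\]
applied to representatives with disjoint supports, defines a symmetric pairing \eqref{eq0}. The groups $CH^*(X)^\sharp$ are stable under correspondences, and $\langle\Gamma_*\alpha,\beta\rangle=\langle\alpha,\Gamma^*\beta\rangle$.\\
b) If $B$ is smooth over a field, the pairing agrees with that of \cite{kahn} on algebraically trivial cycles. It also agrees with it on cycles which have a locally homologically trivial extension to a regular model.\\
c) $CH^i(X)^\sharp$ contains the smash-nilpotent cycles. In a family as in Theorem \ref{deform}, defined over $K$, the cycle $\alpha_{t_0}$ lies in $CH^i(V_{t_0})^\sharp$ if and only if $\alpha_{t_1}$ lies in $CH^i(V_{t_1})^\sharp$.\\
d) $CH^i(X)^\sharp$ contains all homologically trivial cycles in each of the following cases:
\begin{enumerate}
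\item[(i)] $X$ is a complete intersection of odd dimension in a projective space;
\item[(ii)] $K$ is a number field and $X$ is an abelian variety;
\item[(iii)] $B$ lies over a field;
\item[(iv)] for all $b$, the weight-monodromy conjecture holds in dimensions $\le d$ over the finite extensions of $\sO_b$.
\end{enumerate}
In cases {\rm(ii)--(iv)}, Beilinson's $l$-adic index at $b$ of two $l$-adically trivial cycles equals $\langle\alpha,\beta\rangle_{\sO_b}$, for $l$ invertible at $b$. It is therefore rational and independent of $l$.
\end{thm}

\begin{proof}
a) Disjoint representatives exist by the moving lemma. For almost all $b$ there is a smooth model over $\sO_b$ in which their closures are disjoint. There $\mu=0$, so the closures are admissible and the local term vanishes.

Suppose that $\alpha$ is rationally trivial. By the moving lemma for higher Chow groups \cite{bloch2}, $\alpha=\Gamma_*([0]-[\infty])$ for a cycle $\Gamma$ on $\P^1\times X$ which avoids $\{0,\infty\}\times|\beta|$. Then $\Gamma^*\beta$ is an admissible divisor on $\P^1$, supported away from $0$ and $\infty$. It has degree $0$ by Lemma \ref{criterion}. Let $u\in K^*\otimes\Q$ be the value of the coordinate function on it. By Proposition \ref{corr} b) and c),
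\begin{equation}\label{principal}
\langle\alpha,\beta\rangle_{\sO_b}=\langle[0]-[\infty],\Gamma^*\beta\rangle_{\sO_b}=v_b(u).
\end{equation}
So the sum is a principal divisor. The other claims follow from Proposition \ref{corr} and the moving lemma.

b) On locally homologically trivial extensions, Kahn's pairing is the push-forward of the intersection product. So the second claim follows from Proposition \ref{corr} c). For algebraically trivial cycles, the functoriality of both pairings reduces us to divisors of degree $0$ on a curve. These have such extensions over each $\sO_{B,b}$.

c) follows from Proposition \ref{smash} and Theorem \ref{deform}.

d) Case (i) follows from Corollary \ref{ci}, and cases (iii) and (iv) from Theorem \ref{compare}. In case (ii), $X$ acquires a projective strictly semistable model after a finite extension \cite{kun2}. We choose the chain of hypersurface sections over a finite extension of the local field. Its generic fibres are smooth complete intersections in an abelian variety. For these, the weight-monodromy conjecture is a theorem of Wear \cite{wear}, who extends the method of Scholze \cite{scholze}. So Theorem \ref{compare} applies again.
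\end{proof}

\subsection{Number fields}
Let $K$ be a number field and $B=\Spec\sO_K$. At an archimedean place $v$, the local height $\langle\,,\rangle_v$ of disjoint homologically trivial cycles is defined unconditionally and is compatible with correspondences \cite[\S 3]{bei}, \cite{bloch}. We normalise it as in the product formula.

\begin{cor}\label{numberfield}
The sum
\[\sum_b\langle\alpha,\beta\rangle_{\sO_b}\log\#k(b)+\sum_{v\mid\infty}\langle\alpha,\beta\rangle_v\]
defines a real-valued pairing on the homologically trivial classes in $CH^*(X)^\sharp$, compatible with correspondences. It extends the Beilinson--Bloch pairing of cycles having locally homologically trivial extensions to a regular model. It is defined on all smash-nilpotent cycles on any $X$, and on all homologically trivial cycles in cases {\rm(i)}, {\rm(ii)} and {\rm(iv)} above.
\end{cor}

\begin{proof}
The analogue of \eqref{principal} holds at the archimedean places, with the same $u$. We conclude by the product formula, Proposition \ref{corr} c) and Theorem \ref{main}.
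\end{proof}

\begin{qn}
Can one prove that every homologically trivial cycle is admissible, without assuming the weight-monodromy conjecture?
\end{qn}

\section{An index theorem}\label{s6}

In this section, $B$ is smooth and projective of dimension $\delta$ over an algebraically closed field $k$.

\begin{thm}\label{index}
Let $L$ and $\ell$ be ample classes on $X$ and $B$. Let $2\le2i\le d+1$, and let $\alpha\in CH^i_l(X)$ satisfy $L^{d+2-2i}\alpha=0$. Then
\[(-1)^i\deg\big(\langle\alpha,L^{d+1-2i}\alpha\rangle\cdot\ell^{\delta-1}\big)\ge0.\]
\end{thm}

We need a limit argument of the type used by de Cataldo and Migliorini \cite{dcm}. Let $Y\to S$ be a morphism of projective varieties over an algebraically closed field, with $Y$ rationally smooth of dimension $n$. Let $M$ be the pull-back of an ample class, and let $M'$ be relatively ample. Let $P$ be the perverse filtration of $H^*(Y,\Q_l)$, indexed so as to be self-dual.

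Then $MP_r\subset P_r$ and $M'P_r\subset P_{r+2}$. The sum of the two induced operators satisfies hard Lefschetz on $\Gr^P$, by the decomposition and relative hard Lefschetz theorems \cite[\S 6.2]{bbd}. Let $\bar p$ be its primitive projector in degree $n$. Let $p_\epsilon$ be the primitive projector of $M+\epsilon M'$ on $H^n(Y,\Q_l)$.

\begin{lemma}\label{limit}
For $x,y\in P_0H^n$, the rational function $\epsilon\mapsto\int p_\epsilon x\cdot y$ is regular at $0$. Its value there is $\int\bar p\bar x\cdot\bar y$, where $\bar x,\bar y$ are the images in $\Gr_0^P$.
\end{lemma}

\begin{proof}
Split $P$, put $\epsilon=\tau^2$, and transport everything by the automorphism which is $\tau^{-r}$ on $\Gr^P_r$. The operator $M+\epsilon M'$, the pairing, $x$ and $y$ all become polynomial in $\tau$. At $\tau=0$ they specialise to their graded versions. Since hard Lefschetz holds there, the primitive projector specialises as well.
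\end{proof}

An element of $\Q_l(\epsilon)$ which takes values in $\Q_{\ge0}$ at all small positive rationals lies in $\Q(\epsilon)$. If it is regular at $0$, its value there is in $\Q_{\ge0}$. We shall use this twice.

\begin{proof}[Proof of Theorem \ref{index}]
a) Restrict to the geometric generic complete intersection curve for a multiple of $\ell$. It meets any given finite set of prime divisors transversally, over their generic points. Beilinson's index is unchanged by extensions of ramification index $1$. So by Theorem \ref{main} d) we may assume $\delta=1$.

b) Restrict $\alpha$ to a smooth linear section of dimension $2i-1$. By functoriality, we may assume $d=2i-1$. By weak Lefschetz, the hypothesis now says that $L$ kills the Abel--Jacobi class $\nu\in H^1(B,j_*H^d(X_{\bar K},\Q_l))$ of $\alpha$. Here $j$ is the inclusion of the generic point.

c) Choose a projective model of $X$ on which a multiple of $L$ extends to a relatively ample class. Let $\pi$ be an alteration of it by a smooth projective $k$-variety $\sX'$. Extend $\pi^*\alpha$ to $\sX'$. At each bad fibre, take the motivated correction of Theorem \ref{compare} on a semistable alteration, push it forward and divide by the degree. We obtain a motivated class $\tilde\alpha\in A^i(\sX')$ whose $l$-adic component vanishes on every fibre. By the projection formula,
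\[\int\tilde\alpha^2=\deg\pi\cdot\deg\langle\alpha,\alpha\rangle.\]
For the perverse filtration of $\sX'\to B$, the class $\tilde\alpha$ lies in $P_0$. Its image in $\Gr^P_0$ is $\pi^*\nu$.

d) Let $L'$ be ample on $\sX'$, and put $L_\epsilon=\pi^*L+\epsilon L'$ for rational $\epsilon>0$. Let $q_\epsilon$ be the primitive projector of $L_\epsilon$ on $H^d(X'_{\bar K},\Q_l)$. Apply Lemma \ref{limit} to $\sX'\to B$ with $M'=L_\epsilon$. The class $M$ acts by zero on the summand $H^1(B,j_*H^*(X'_{\bar K}))$ of $\Gr^P$, so $\bar p$ acts there through $q_\epsilon$. Theorem \ref{tool} gives
\[(-1)^i\int q_\epsilon\pi^*\nu\cdot\pi^*\nu\in\Q_{\ge0}.\]

e) Apply Lemma \ref{limit} to $X'_{\bar K}\to X_{\bar K}$, with $M=\pi^*L$ and $M'=L'$. The source is rationally smooth because $X'$ is regular. Summands with full support occur only in perverse degree $0$. So $L'$ acts by zero on the summand $H^*(X_{\bar K})$ of $\Gr^P$. Hence $\pi_*q_\epsilon\pi^*/\deg\pi$ specialises at $\epsilon=0$ to the primitive projector of $L$, which fixes $\nu$. Thus $(-1)^i\int\tilde\alpha^2=(-1)^i\int(\pi^*\nu)^2\ge0$.
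\end{proof}

\appendix
\section{Proof of Theorem \ref{tool}}

A motivated class is built from finitely many varieties, morphisms and cycles. By spreading out and smooth proper base change, we may assume $k=\bar\F_p$. (To compare two primes in characteristic $0$, take $p$ different from both.)

We add crystalline cohomology to $H^*$ as the component $l=p$. By \cite{km}, weak and hard Lefschetz hold in every component, and the K\"unneth projectors are given by the same algebraic cycles in all of them. Moreover, the trace of an algebraic correspondence on $H^a$ is rational and independent of the component. Put
\[A=A^0(\Spec k),\qquad \Sigma=\Q^*\cdot(A^*)^2.\]
We shall show that $1+a^2\in\Sigma$ for all $a\in A$, and deduce that $A=\Q$ by a $2$-descent on the circle.

\subsection{Denominators}
A \emph{denominator} is an algebraic class $g$ on a connected polarised variety $(Y,L)$ such that $Lg=0$ and $\|g\|^2\in\Q^*$. Exterior products of denominators are denominators. Fractions of this kind appear in \cite{osullivan}.

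\begin{lemma}\label{denom}
For any motivated class $x$, there is a denominator $g$ such that $x\times g$ is algebraic.
\end{lemma}

\begin{proof}
The classes with this property are stable under all the operations. By \cite[1.4]{kleiman}, it suffices to treat the inverse of
\[\theta=\bigoplus L^{d-a}:M=\bigoplus H^a(Y)\to M'=\bigoplus H^{2d-a}(Y),\]
where $a$ runs through the integers $\le d=\dim Y$ of a given parity.

Let $b$ be the rank of $M$, and view $\theta$ as an algebraic class in $M'\otimes M'$. Antisymmetrising $\theta^{\otimes b}$ gives an algebraic class $g=\det\theta\in(\det M')^{\otimes2}$ on $Y^{2b}$. The polarisation kills $g$, because $L$ acts nilpotently on $M'$. Since $w$ is multiplicative, $\|g\|^2$ is a nonzero rational multiple of $\det(w\theta|M)^2$. This is in $\Q^*$, as $w\theta$ acts by a nonzero rational scalar on each Lefschetz component.

By Cramer's rule, $\theta^{-1}\times g$ is a rational multiple of the antisymmetrisation of $\mathrm{id}_M\otimes\mathrm{id}_M\otimes\theta^{\otimes(b-1)}$. It is therefore algebraic.
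\end{proof}

\subsection{Discriminants}
Let $M$ be the image of a motivated projector on some $H^a(Y)$, with the same rank in all components. A motivated bilinear form $q$ on $M$ is \emph{split} if there is a motivated $\omega\in\det M$ with $q(\omega,\omega)\in\Q^*$.

\begin{lemma}\label{split}
a) Tensor products of split forms are split. If two of $q$, $q'$, $q\perp q'$ are split, so is the third.\\
b) If $q$ and $q(\cdot,u\,\cdot)$ are both split, then $\det u\in\Sigma$.\\
c) Suppose that $q$ has a motivated inverse. Then $q$ is split if it is alternating. It is also split if it is symmetric and has a motivated skew-adjoint endomorphism $s$ with $\det s\in\Q^*$.
\end{lemma}

\begin{proof}
For a), take products and contractions of the classes $\omega$. For b), the two classes differ by a factor $b\in A$, and $b^2\det u\in\Q^*$. In the first case of c), take the top exterior power of $q^{-1}\in\bigwedge^2M$. In the second, apply this to $q(\cdot,s\,\cdot)$.
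\end{proof}

The next proof uses symmetric powers and the group law, as in Deligne's approach to determinants of cohomology and Katz's elliptic convolution \cite{katzconv}.

\begin{prop}\label{middle}
If $\dim Y=2n$, the cup product on $H^{2n}(Y)$ is split.
\end{prop}

\begin{proof}
We use induction on $n$, and may take $Y$ connected and $n>0$.

\subsubsection*{Step 1} Choose a Lefschetz pencil $\tilde Y\to\P^1$ of divisors of class $h$, with base locus $Y_2$. Let $E$ be an elliptic curve with an automorphism $\sigma$ of order $3$. Identify $E/\sigma$ with $\P^1$ so that the branch points avoid the critical values. Then $T=\tilde Y\times_{\P^1}E$ is a smooth divisor in $Y\times E$, with ample class $L=h+\eta$, where $\eta$ has degree $3$ on $E$. The projection $g:T\to E$ has only nondegenerate critical points.

The kernel of $H^*(Y\times E)\to H^*(T)$ is $\Ker L$, by the Lefschetz theorems. Let $P^a$ be the primitive cohomology of $Y$. On $P^a[h]\otimes H^*(E)$, for $a<2n$, this kernel is generated over $H^*(E)$ by $(h-\eta)h^{2n-a-1}P^a$. So the image $I$ of $\bigoplus_{a<2n}P^a[h]\otimes H^*(E)$ is a free $H^*(E)$-module. We have a motivated orthogonal decomposition
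\[H^*(T)=I\perp V,\qquad V=P^{2n}\perp H^{2n}(T)_{\rm van}.\]
The ideal $\mathfrak m=H^{>0}(E)$ kills $V$. The rank $v$ of $V$ equals $\chi(T)$, which is the number of critical points of $g$.

By Lemma \ref{split} c) with $s=\sigma-\sigma^{-1}$, the orthogonal of $V^\sigma$ in $V$ is split. The space $(I^{2n})^\sigma$ has the motivated Lagrangian $\eta(I^{2n-2})^\sigma$. So it is split too: take $s=1$ on this Lagrangian and $s=-1$ on a Lagrangian complement. Up to rational scalars,
\[(I^{2n})^\sigma\perp V^\sigma=H^{2n}(\tilde Y)=H^{2n}(Y)\perp H^{2n-2}(Y_2).\]
It therefore suffices to show that $V$ is split. We may assume $v>0$, hence $v\ge3$.

\subsubsection*{Step 2} Put $W=T^v$, of dimension $2m=2nv$, and let $G=\sum g(x_j):W\to E$. A superscript $-$ denotes the part where $\mathfrak S_v$ acts by the sign. Write $H^*(W)=J\perp V^{\otimes v}$. Since $H^*(E)$ is a Hopf algebra and $I$ is free, $J$ is free over $G^*H^*(E)$. We have $H^*(W)^-=J^-\oplus\det V$.

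Fix $l\ne p$. We claim that $\det V$ is supported on a fibre of $G$. For a nontrivial local system $\sL$ of rank one on $E$, weak Lefschetz shows that $H^*(T,\sL)$ is concentrated in degree $2n$, of dimension $v$. So $H^*(W,G^*\sL)^-$ is a line. A simple perverse sheaf on $E$ is either lisse of rank one or has positive Euler characteristic. By the decomposition theorem, $(RG_*\bar\Q_l)^-$ is thus a sum of shifts of constant sheaves and of one simple perverse sheaf $\sA$ with $\chi(\sA)=1$.

The convolution $\sA*[-1]^*D\sA$ is semisimple, and each of its twists has one-dimensional cohomology, in degree $0$. So it is simple and perverse. Its stalk at $0$ has nonzero $H^0$, so it is punctual. By the Grothendieck--Ogg--Shafarevich formula, its generic rank is twice that of $\sA$. Hence $\sA$ is supported at a point $c$.

The cohomology of $\sA$ is a line which is killed by $\mathfrak m$ and is not contained in $\mathfrak mH^*(W)$. So it agrees with $\det V$ modulo $G^*[c]\cdot J$. This proves the claim, for the fibre $X_0=G^{-1}(c)$.

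The singularities of $X_0$ are ordinary double points. Let $X$ be their blow-up, with exceptional quadrics $Q_\nu$ and their sum $Q$. Let $i:X\to W$ be the natural map. Quadrics have no odd cohomology, so a generator of $\det V$ is of the form $i_*\xi$ with $\xi\in H^{2m-2}(X)^-$. After adding multiples of the $Q_\nu^{m-1}$, the class $\xi$ is orthogonal to
\[S=\Big(i^*J^{2m}+\sum_\nu\Q_l\,Q_\nu^m\Big)^-.\]
Thus $S\ne H^{2m}(X)^-$ in the $l$-adic component.

The same then holds in \emph{every} component. Indeed $i^*$ kills $\mathfrak mJ$, and the form $\int_Xxy$ is perfect on $J/\mathfrak mJ$ by freeness. So $i^*J=J/\mathfrak mJ$. The $Q_\nu^m$ are orthogonal to it and to each other, with nonzero squares. By \cite{km}, the dimensions of $S$ and of $H^{2m}(X)^-$ are therefore independent of the component.

\subsubsection*{Step 3} In each component, choose $\xi\ne0$ in $H^{2m-2}(X)^-$ orthogonal to $S$. Put $\omega=i_*\xi\in\det V$. In the blow-up of $W$ at the double points, the divisor $X$ has normal class $-2Q$, and the push-forward of $\xi$ has no exceptional component. Hence
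\begin{equation}\label{A1}
i^*\omega=-2Q\xi.
\end{equation}

Let $p_j:W\to T^{j-1}\times Y\times T^{v-j}$ be the projection. It embeds $X_0$ as a divisor, whose normal class is the pull-back $L_j$ of $L$ from the $j$-th factor. The same argument gives $i^*p_j^*p_{j*}\omega=(L_j-2Q)\xi$.

Pushing forward to $Y$ and pulling back acts by $3$ on $P^{2n}$ and by $0$ on $H^{2n}(T)_{\rm van}$. So $\sum p_j^*p_{j*}$ acts on $\det V$ by $3b$, where $b$ is the rank of $P^{2n}$. Summing over $j$ and using \eqref{A1}, we get
\[\Big(\sum L_j-\epsilon Q\Big)\xi=(2v-6b-\epsilon)\,Q\xi.\]
For small rational $\epsilon>0$ the class on the left is ample. So $Q\xi\neq0$ by hard Lefschetz.

Each $\xi|_{Q_\nu}$ is a multiple of the difference $\delta_\nu$ of the two rulings. A transposition fixing a double point preserves the rulings, since it fixes a maximal isotropic subspace. So only the double points with distinct coordinates contribute, and they form a single free orbit. We can therefore normalise $\xi$ in each component so that $Q\xi$ is the algebraic class $\sum_\tau\sgn(\tau)\,\tau_*\delta_{\nu_0}$. The last displayed formula then shows that $\xi$ is motivated, and hence so is $\omega$. By \eqref{A1}, $\int\omega^2=-2\,v!\,\delta_{\nu_0}^2\in\Q^*$.
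\end{proof}

\begin{prop}\label{mixed}
Let $\dim W=j+m$, and let $D_1,\dots,D_m$ be ample $\Q$-divisors. The form $\int xyD_1\cdots D_m$ on $H^j(W)$ is split. If $j$ is even, it is unimodular on $H^j(W,\Z_l)/\text{torsion}$ for almost all $l$.
\end{prop}

\begin{proof}
The cases $j=0$ and $m=0$ are known. By weak Lefschetz we may assume $m=1$. If $j$ is odd, Lemma \ref{split} c) applies. So let $j>0$ be even and $W$ connected. Blowing up a point adds an orthogonal algebraic line, so we may assume that the Betti number $b_j(W)$ is even.

Let $X\in|tD_1|$ be smooth, with $t$ large and divisible, and write $H^j(X)=H^j(W)\perp V$. Then $\chi(X)$ is even, so $V$ has even rank. For $t$ large, the geometric monodromy group of $V$ over the space of smooth members is the full orthogonal group, in every characteristic \cite[4.4]{weil2}, \cite[Th. 2.2.4]{katz}.

By Chebotarev we can choose $X$ over a finite field so that the normalised Frobenius $\varphi$ has no eigenvalue on $V$ equal to $\pm1$ or to one of its eigenvalues on $H^j(W)$. Its characteristic polynomial on $V$ is rational and the same in all components. So $V$ is split, by Lemma \ref{split} c) with $s=\varphi-\varphi^{-1}$. By Proposition \ref{middle}, $H^j(W)$ is split.

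The projector onto $H^j(W)$ is a rational polynomial in $\varphi$. So for almost all $l$ it preserves the unimodular lattice $H^j(X,\Z_l)/\text{torsion}$. The lattice coming from $W$ is saturated in it, by weak Lefschetz with finite coefficients. This gives the last claim.
\end{proof}

\subsection{Permanents}
Let $(Y,h)$ be a connected polarised variety of dimension $j+r$, with $j>0$ even and $r>0$. Let $Z$ be an algebraic class of dimension $j$ with $hZ=0$. Define $u$ on $H^j(Y)$ by $h^ru(x)=Zx$. Then $u$ is motivated, kills $hH^{j-2}(Y)$, and has image in the primitive part $P$. Let $f\in A[T]$ be its characteristic polynomial.

For $\Pi\in\Q[T_1,\dots,T_m]$ and monic $f_1,\dots,f_m\in A[T]$, let $\Pi[f_1,\dots,f_m]\in A$ be the resultant $\prod\Pi(\lambda_1,\dots,\lambda_m)$, where $\lambda_i$ runs through the roots of $f_i$. It is multiplicative in each $f_i$.

\begin{prop}\label{perm}
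There are rationals $0<c_0<c_1$ with the following property. Let $(\alpha_{is})$ and $(\beta_{is})$ be $m\times m$ matrices of positive rationals, and let $\Pi$ be the permanent
\[\Pi=\per\big(\alpha_{is}(c_0+T_i)+\beta_{is}(c_1+T_i)\big).\]
Then $\Pi[f_1,\dots,f_m]\in\Sigma$ whenever each $f_i$ is $f$ or $T$.
\end{prop}

\begin{proof}
The logarithm of the total Segre class maps $K_0(Y)\otimes\Q$ onto $CH^{>0}(Y)$. Every element of $K_0(Y)$ is a vector bundle up to a trivial one. So there is a bundle $\sE$ of rank $e+1>j$ with total Segre class $1+\nu Z$, for some $\nu>0$. Let $\zeta$ be the tautological class on $\P(\sE)$, and also on $Y\times\P^e$. Choose $t>0$ such that $L_0=\zeta+th$ and $L_1=L_0+h$ are ample on both.

Let $W\subset\P(\sE)$ and $W_0\subset Y\times\P^e$ be smooth complete intersections of dimension $j+1$, cut by the same multiple of $L_0$. Let $x,y\in H^*(Y)$ and let $\phi$ be a monomial in $\zeta,h$. Since $hZ=0$, the integrals of $xy\phi$ over $W$ and over $W_0$ agree, unless $\phi=\zeta$ and $\deg x+\deg y=2j$. For $x,y\in P$ and $\epsilon=0,1$ one finds
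\[\int_Wxy L_\epsilon=c\int_Yxh^r(c_\epsilon+u)y,\qquad\int_{W_0}xyL_\epsilon=c\,c_\epsilon\int_Yxh^ry.\]
Here $c\in\Q^*$, $\nu c_0=\binom{e+r}rt^r$ and $\nu(c_1-c_0)=\binom{e+r-1}{r-1}t^{r-1}$.

Let $R$ and $U$ be the $\Q[L_0,L_1]$-submodules of $H^*(W)$ generated by $H^{<j}(Y)$ and by $P$. Define $R_0,U_0\subset H^*(W_0)$ likewise. By the comparison of integrals, $R\perp U$. By the Lefschetz theorems, $R+U$ is everything outside degree $j+1$, and $U=P\oplus L_0P$.

In degree $j+1$, $R_0$ is the orthogonal of the primitive part of $H^{j+1}(Y)$ in $H^{j+1}(Y\times\P^e)$. Its pairing therefore has a motivated inverse. The space $R^{j+1}$ has the same description and the same pairing. We get motivated orthogonal decompositions
\[H^*(W)=R\perp U\perp M,\qquad H^*(W_0)=R_0\perp U_0\perp M_0.\]
The spaces $M$ and $M_0$ lie in the odd degree $j+1$ and are killed by $L_0$ and $L_1$. Moreover $R\simeq R_0$ as modules with a pairing: both are the quotient of $H^{<j}(Y)[L_0,L_1]$ by the radical of the same form.

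Let $U_1$ be $H^*(\P^1)$, shifted to degrees $j$ and $j+2$, with $L_\epsilon$ acting as a class of degree $c_\epsilon$. Then $U_0=P\otimes U_1$. For an $m$-tuple of the above modules, consider the form $\int xyD_1\cdots D_m$ on the part of degree $mj$ of their tensor product, where
\[D_s=\sum_i\big(\alpha_{is}L_0^{(i)}+\beta_{is}L_1^{(i)}\big).\]
This form is additive in each module, for orthogonal sums.

Suppose that all the modules are among $H^*(W)$, $H^*(W_0)$, $U_0$, $U_1$, $M$ and $M_0$. Then the form is a tensor product of copies of the split spaces $P$, $M$, $M_0$ with a form as in Proposition \ref{mixed}. So it is split. Applying Lemma \ref{split} a) in one variable at a time, we may also allow $R$, and then $U$.

If each module is $U$ or $U_1$, the part of degree $mj$ is a tensor power of $P$. Up to a rational scalar, the form is the standard one composed with $\Pi(u_1,\dots,u_m)$, where $u_i$ is $u$ or $0$. We conclude by Lemma \ref{split} b).
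\end{proof}

\begin{lemma}\label{poly}
Every binary form of degree $m\ge1$ in $S_0,S_1$ whose coefficients are all positive rationals equals $\per(\alpha_{is}S_0+\beta_{is}S_1)$ for some positive rational matrices.
\end{lemma}

\begin{proof}
First let column $s<m$ have $S_1$ in row $s$, $S_0$ in row $s+1$, and zeros elsewhere. The permanent is then
\[\sum_i(\alpha_{im}S_0+\beta_{im}S_1)S_1^{i-1}S_0^{m-i}.\]
This is a surjective linear function of the last column, and the given form is its value at a strictly positive vector. Both properties persist when the first $m-1$ columns are slightly perturbed to positive rational ones. Rational solutions of the resulting linear system are dense among the real ones.
\end{proof}

Put $S_\epsilon=c_\epsilon+T$. For rational $D>0$, the polynomial $T^2+D$ is a positive definite quadratic form in $S_0,S_1$. By P\'olya's theorem \cite[2.24]{hlp}, its product with a high power of $S_0+S_1$ has positive coefficients. So does the linear form $T+c$, for $c_0<c<c_1$. Lemma \ref{poly} applies to both.

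\begin{cor}\label{pyth}
For $a\in A$ one has $1+a^2\in\Sigma$. Moreover $a-t\in A^*$ for all rational $t$ in some nonempty open interval.
\end{cor}

\begin{proof}
Choose a denominator $g$ on a variety $Y_1$ with $ag$ algebraic, and let $n$ be its dimension. If $n=0$ then $a\in\Q$, so assume $n>0$. On $Y=Y_1^5$, let $Z$ be $a$ times the sum of the ten exterior products with two factors $g$ and three factors a point. Here $j=2n$. As $Zx$ is killed by $h$, the operator $u$ is a nonzero rational multiple of $x\mapsto w(Zx)$. This is computed factor by factor.

The operator $u$ kills the K\"unneth components with at least three factors of positive degree. Those with exactly two such factors form ten isomorphic stable subspaces. On the remaining subspace $H^j(Y_1)^{\oplus5}$, $u$ is the tensor product of the adjacency matrix of the complete graph with a rational multiple of $x\mapsto a\,w(gx)\,wg$. The last operator has rank $\le1$, and its trace is $a\|g\|^2$ times a nonzero rational. After rescaling $Z$,
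\[f=T^b\,(T-a)\,(T+a/4)^4\,f_0^{10}\qquad\text{with }f_0\in A[T].\]
By multiplicativity, Proposition \ref{perm} gives $\Pi(a,\dots,a)\in\Sigma$. Indeed all the resultants involved divide a unit, and the factors with even exponent contribute squares. We conclude by Lemma \ref{poly} and the remarks after it.
\end{proof}

\subsection{End of the proof}
a) We first note that $A$ is contained in the ring of finite ad\`eles of $\Q$. Let $ag$ be algebraic, with $g$ a denominator. Since crystalline Frobenius acts on $g$ and on $ag$ by the same power of $p$, we have $a_p\in\Q_p$. And $a=(ag,g)/\|g\|^2$ is $l$-integral for almost all $l$, by Proposition \ref{mixed}.

Let $\mathbf T$ be the torus of norm one elements of $\Q(i)$. For $a\in A$, put $z(a)=(a+i)/(a-i)\in\mathbf T(A)$. These are exactly the $z\in\mathbf T(A)$ such that $z-1$ is a unit. Let $\Omega$ be the set of products $\rho z(a)$ with $\rho\in\mathbf T(\Q)$. We claim that every $z\in\Omega$ is of the form $\rho z_1^2$, with $\rho\in\mathbf T(\Q)$ and $z_1\in\Omega$.

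We may take $z=z(a)$. Write $1+a^2=cb^2$ with $c\in\Q^*$ and $b\in A^*$. Then $c$ is a norm from $\Q(i)$ at every finite place. By reciprocity and the Hasse principle, $c=\gamma\bar\gamma$ with $\gamma\in\Q(i)$. (Reciprocity is put to a related use by Ancona \cite{ancona}.) Put $z_1=(a+i)/\gamma b\in\mathbf T(A)$, so that $z_1^2=z\bar\gamma/\gamma$.

For $\rho\in\mathbf T(\Q)$, define $t$ by $z(t)=\rho^{-2}\gamma/\bar\gamma$. Then $(\rho z_1)^2-1$ is a unit times $a-t$. These values of $t$ are dense in $\mathbf R$. So $\rho z_1-1$ is a unit for some $\rho$, by Corollary \ref{pyth}. This proves the claim.

Thus $z=\rho_nz_n^{2^n}$ for all $n$, with $\rho_n\in\mathbf T(\Q)$. The element $z$ is a finite id\`ele of $\Q(i)$ of norm $1$, so it has the same divisor as some $\rho\in\mathbf T(\Q)$. The divisor of $\rho_n/\rho$ is divisible by $2^n$, so $\rho_n/\rho\in\mu_4\mathbf T(\Q)^{2^n}$. After multiplying $\rho$ by an element of $\mu_4$, we find that $z/\rho$ is a $2^n$-th power in $\mathbf T(A)$ for all $n$. In $\Q_2(i)^*$ only $1$ has this property. Hence the $2$-adic component $z_2$ equals $\rho$.

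It follows that $a_2\in\Q$ for all $a\in A$. Subtracting it, suppose $a_2=0$. For $x\in\Q$ the $2$-adic component of $z(xa)$ is $-1$, so $-z(xa)$ is a square in $\mathbf T(A)$. If $a_l\ne0$, the $l$-adic components of these elements are dense in $\mathbf T(\Q_l)$. But the squares form a proper closed subgroup of $\mathbf T(\Q_l)$. So $a=0$, and $A=\Q$.

b) The Lefschetz decomposition is orthogonal, so we may assume $Lx=0$. Replacing $x$ by $x\times g\times g$ for a suitable denominator $g$, we may also assume that $x$ is algebraic. Let $n$ be its dimension. The case $n=0$ is clear.

For $n>0$, consider $x_0=\prod_{s=1}^n(h_{2s-1}-h_{2s})$ on $(\P^1)^{2n}$, where the $h_s$ are the point classes of the factors. It is killed by the polarisation, and $\|x_0\|^2=2^n$. Take $Z=x\times x_0$. Then $u$ is a nonzero rational multiple of $y\mapsto*(Zy)$. Hence $1\times*x_0$ is an eigenvector of $u^2$, and the eigenvalue is a positive multiple of $\|x\|^2\|x_0\|^2$.

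Suppose that this eigenvalue is $-D<0$. Then $f$ has a root $\lambda$ with $\lambda^2+D=0$. By Lemma \ref{poly}, we can choose $\Pi$ in Proposition \ref{perm} with $\Pi(T,\dots,T)$ divisible by $T^2+D$. Then $\Pi[f,\dots,f]=0$, which is not in $\Sigma$. This contradiction shows that $\|x\|^2\ge0$.\qed

\end{document}
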